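\documentclass[reqno,11pt]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathsf W}
\newcommand{\D}{\mathsf D}
\newcommand{\PP}{\mathsf P}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[Invariant measures with additive common noise]
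{Uniqueness and exponential stability of the invariant measure for McKean--Vlasov equations with additive common noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conditional law of a McKean--Vlasov diffusion in $\R^d$ subject to an additive common noise. Without this noise there may be several equilibria. We prove that a common noise of any positive intensity yields a unique invariant measure, which attracts every initial law exponentially fast, whatever the strength of the interaction and the positive intensity of the individual noise. We first treat linear attraction in a general confining potential. We then treat every smooth interaction kernel with bounded derivatives, in a polynomial potential with radial leading term of degree at least four. For quartic potentials in dimension one the kernel is required to be analytic. The second result is false in degree two. As a consequence, the empirical measure of the particle system equilibrates at a rate independent of the number of particles.
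\end{abstract}
\maketitle

\section{Introduction}

Many systems in statistical physics, neuroscience and economics consist of a large number of similar agents, each of which feels the average effect of the others. Such systems often undergo phase transitions: the same microscopic rules are compatible with several macroscopic equilibria.

In a standard model, $n$ particles in $\R^d$ move in a potential $V$ and interact through a kernel $K$:
\begin{equation}\label{particles}
\dd X^i=\Big[-\nabla V(X^i)+\frac1n\sum_{j=1}^nK(X^i-X^j)\Big]\dd t+\sigma\,\dd B^i+\sigma_0\,\dd B^0 .
\end{equation}
Here $B^0,\dots,B^n$ are independent Brownian motions in $\R^d$. The common noise $B^0$ describes fluctuations of the environment. As $n\to\infty$ one obtains the McKean--Vlasov equation (see \cite{CD})
\begin{equation}\label{MV}
\dd X=\big[-\nabla V(X)+K*\mu_t(X)\big]\dd t+\sigma\,\dd B+\sigma_0\,\dd B^0,\qquad \mu_t=\Law(X_t\,|\,B^0).
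\end{equation}
The conditional law is a Markov process on the space of probability measures. It solves
\begin{equation}\label{SPDE}
\dd\mu=\Big[\frac{\sigma^2+\sigma_0^2}{2}\Delta\mu+\operatorname{div}\big(\mu\,(\nabla V-K*\mu)\big)\Big]\dd t-\sigma_0\nabla\mu\cdot\dd B^0 .
\end{equation}

When $\sigma_0=0$, equation \eqref{SPDE} is deterministic and may have several equilibria. The classical example is the Curie--Weiss model of Dawson \cite{Daw}, with $V(x)=x^4/4-x^2/2$ and $K(z)=-Jz$, which has three equilibria for small $\sigma$. See also \cite{HT,CGPS}. In this regime the particle system is metastable, with transition times that grow exponentially in $n$ \cite{DG}.

It is natural to ask whether the common noise removes the phase transition, in the sense that \eqref{SPDE} has exactly one invariant measure. Uniqueness has been obtained for equations driven by infinite-dimensional noises \cite{ABKO,DH}. In \eqref{SPDE}, however, the noise has dimension $d$ and only translates the measure. Maillet \cite{Mai} treated convex potentials, and nonconvex ones when $\sigma=0$. Bao and Wang \cite{BW} treated one-dimensional equations with weak interaction. The closest work is that of Delarue, Tanr\'e and Maillet \cite{DTM}. They prove uniqueness for nonconvex potentials when the interaction attracts the particles to their conditional mean and $\sigma$ is small. To our knowledge, the question has remained open outside such regimes, even for the Curie--Weiss model. We know of no result for strong interactions that are not attractive.

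Our starting point is the work of Di Primio, Scarpa and Zanella \cite{DSZ} on the stochastic Allen--Cahn--Navier--Stokes system. There the noise can be shifted in finitely many directions of one of two coupled equations. They nudge these directions and let dissipation control the rest. A stability estimate involving higher norms of only one of the two solutions then gives a Foias--Prodi estimate in expectation, and hence a generalised coupling in the sense of \cite{GHMR,KS,BKS}. For \eqref{SPDE}, the barycentre plays the role of the forced modes and the shape of the measure plays the role of the unforced equation.

Let us describe the difficulties. The argument of \cite{DSZ} needs large dissipation in the unforced equation. For linear attraction we avoid such a condition by choosing the nudging so that it cancels the difference of the two mean fields exactly. Both measures then solve the same linear equation, which contracts by Eberle's reflection coupling \cite{Ebe}.

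For a general kernel no translation cancels this difference, and the shift has to act indirectly. In the frame moving with the common noise, translations deform the potential. The resulting vector fields $\partial^\alpha\nabla V$ generate all polynomial vector fields, and the interaction does not enter these brackets. The exception is the quartic potential on the line, where they generate only $\mathfrak{sl}_2$. There we separate the interaction from the confinement by a dilation argument. The shift is then computed from the adjoint equation along one of the two solutions.

Several ideas in this second part come from elsewhere. The use of brackets to obtain asymptotic smoothing is due to Hairer and Mattingly \cite{HM06,HM11}, and the extraction of coefficients from polynomials in a Brownian path to Mattingly and Pardoux \cite{MP}. Kuksin, Nersesyan and Shirikyan \cite{KNS} derived contraction from a dense linearised range and compactness. Gaussian versions of that argument appear in \cite{LL,LLL}, and our randomised Cameron--Martin shift is a variant of them. Driving the system into a region of strong convexity is an idea from synchronisation by noise \cite{FGS}.

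\textbf{Main results.} In all statements $\sigma>0$ and $\sigma_0>0$ are arbitrary.
\begin{itemize}
\item For $K(z)=-Jz$ with any $J\ge0$, and $V$ convex at infinity, there is a unique invariant measure and it is exponentially stable (Theorem~\ref{th:linear}).
\item For $V=a|x|^p+\text{(a polynomial of lower degree)}$ with $p\ge4$ even, the same holds for every smooth $K$ with bounded derivatives, uniformly in the initial law (Theorem~\ref{th:main}). No sign, symmetry or gradient structure of $K$ is needed. If $(d,p)=(1,4)$ we assume that $K$ is analytic.
\item In the latter setting, the empirical measure of \eqref{particles} approaches the invariant measure at a rate independent of $n$, up to an error that vanishes with $n^{-1}$ (Corollary~\ref{cor:particles}).
\item For $p=2$ uniqueness can fail for every $\sigma_0$ (Proposition~\ref{prop:quadratic}).
\end{itemize}

\textbf{Plan of the paper.} Section~\ref{sec:setting} fixes notation and assumptions. Section~\ref{sec:eq} contains the stability estimates. Linear interactions are treated in Section~\ref{sec:linear} and general ones in Section~\ref{sec:general}. Section~\ref{sec:further} deals with the particle system and the quadratic case. Appendix~\ref{app:A} proves the a priori estimates, and Appendix~\ref{app:B} computes the Lie algebra.

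\section{Mathematical setting}\label{sec:setting}

\subsection{Notation}
Let $\X$ be the Polish space of probability measures on $\R^d$ with finite first moment, with the $1$-Wasserstein distance $\W$. We write $\ip\mu f=\int f\,\dd\mu$. The set
\[
\F=\{f:\R^d\to\R:\ \Lip f\le1,\ f(0)=0\}
\]
is compact for locally uniform convergence, and $\W(\mu,\tilde\mu)=\sup_{f\in\F}\ip{\tilde\mu-\mu}f$. The sets
\[
\K_M=\{\mu\in\X:\ \ip\mu{e^{|x|}}\le M\}
\]
are compact in $\X$. For $\psi\in C^1(\R^d)$ and $\mu,\tilde\mu\in\K_M$ we put
\[
\|\psi\|_*=\sup_x\frac{|\nabla\psi(x)|}{1+|x|},\qquad
\D(\mu,\tilde\mu)=\sup_{\|\psi\|_*\le1}\ip{\tilde\mu-\mu}\psi .
\]
Then $\W\le\D$, and $\D(\mu,\tilde\mu)\le\E[|X-\tilde X|(1+|X|+|\tilde X|)]$ for every coupling $(X,\tilde X)$ of $\mu$ and $\tilde\mu$.

For $\varphi:\X\to\R$, $\Lip\varphi$ refers to $\W$, and $\osc\varphi=\sup\varphi-\inf\varphi$. Let $E$ be the space of continuous paths $w:[0,1]\to\R^d$ with $w_0=0$, with the supremum norm $\|w\|$. We denote by $\PP$ the law of $\sigma_0B^0$, on $[0,1]$ or on $\R_+$. The total variation distance is the supremum over events. Constants $c,C>0$ may depend on $d,V,K,\sigma,\sigma_0$ and on the indicated parameters.

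\subsection{Assumptions}
The following hold throughout.
\begin{enumerate}[label=\textbf{(A\arabic*)}]
\item\label{A1} We have $\sigma,\sigma_0>0$. The potential $V$ is $C^2$ and its Hessian has at most polynomial growth. There are $\kappa,\kappa_0,R_0>0$ such that $\nabla^2V\ge-\kappa I$ and
\[
(\nabla V(x)-\nabla V(y))\cdot(x-y)\ge\kappa_0|x-y|^2\qquad\text{if }|x-y|\ge R_0 .
\]
\item\label{A2} The kernel $K:\R^d\to\R^d$ is smooth, and each derivative of order at least one is bounded. We set $\Lambda=\Lip K$ and $L=\kappa+2\Lambda$.
\end{enumerate}
For general kernels we also use the following.
\begin{enumerate}[start=3,label=\textbf{(A\arabic*)}]
\item\label{A3} $V(x)=a|x|^p+V_0(x)$, where $a>0$, $p\ge4$ is even and $V_0$ is a polynomial of degree less than $p$.
\item\label{A4} If $(d,p)=(1,4)$, then for some $\delta>0$ the kernel extends holomorphically to the double cone $\{|\operatorname{Im}\zeta|<\delta|\operatorname{Re}\zeta|\}$, where it satisfies $|K(\zeta)|\le Ce^{C|\zeta|^2}$.
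\end{enumerate}

\begin{remark}
Assumptions \ref{A2} and \ref{A4} hold for linear combinations of $z$, $\sin(\omega z)$, $ze^{-bz^2}$ with $b>0$, $z/(1+z^2)$ and $\tanh z$.

Under \ref{A3} we have $\nabla^2V(x)\ge(c|x|^{p-2}-C)I$. By homogeneity, $\int_0^1|x+\theta z|^{p-2}\dd\theta\ge c(|x|^{p-2}+|z|^{p-2})$. So \ref{A3} implies the conditions on $V$ in \ref{A1}. Using also $|\nabla^2V(x)|\le C(1+|x|^{p-2})$ and Young's inequality, we get for all $x,e\in\R^d$ and $z\ne0$
\begin{equation}\label{coercive}
\frac z{|z|}\cdot\big(\nabla V(x+z+e)-\nabla V(x)\big)\ge c\big(|x|^{p-2}|z|+|z|^{p-1}\big)-C\big(|x|^{p-2}|e|+|e|^{p-1}+1\big).
\end{equation}
\end{remark}

\section{Results on the McKean--Vlasov equation}\label{sec:eq}

\subsection{Well-posedness and the transition semigroup}
Fix a continuous path $w$ with $w_0=0$. Freezing $\sigma_0B^0=w$ in \eqref{MV} and setting $Y=X-w$ gives
\begin{equation}\label{Y}
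\dd Y=b_t(Y)\,\dd t+\sigma\,\dd B,\qquad b_t=-\nabla V(\cdot+w_t)+K*\rho_t,\qquad\rho_t=\Law(Y_t),\quad\rho_0=\mu .
\end{equation}
The initial value is always independent of $B$. We write $S_t(\mu,w)=\Law(Y_t+w_t)$.

\begin{prop}\label{prop:stab}
For each $\mu\in\X$, equation \eqref{Y} has a unique solution with $\rho\in C(\R_+;\X)$. Let $Y,\tilde Y$ be the solutions with data $(\mu,w)$ and $(\tilde\mu,\tilde w)$, driven by the same $B$ and started from an optimal coupling. Then
\begin{equation}\label{stab}
\E|Y_t-\tilde Y_t|\le e^{Lt}\Big(\W(\mu,\tilde\mu)+\int_0^t\E\big|\nabla V(Y_s+w_s)-\nabla V(Y_s+\tilde w_s)\big|\,\dd s\Big).
\end{equation}
If $w=\tilde w$, then almost surely
\begin{equation}\label{stabpath}
|Y_1-\tilde Y_1|\le e^L\big(|Y_0-\tilde Y_0|+\W(\mu,\tilde\mu)\big).
\end{equation}
\end{prop}

\begin{proof}
For a prescribed curve $\rho\in C(\R_+;\X)$, the drift is locally Lipschitz and one-sided Lipschitz. Hence the equation has a unique global solution, which propagates moments. For two prescribed curves,
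\[
\frac{\dd}{\dd t}|Y-\tilde Y|\le(\kappa+\Lambda)|Y-\tilde Y|+\Lambda\W(\rho_t,\tilde\rho_t)+|\nabla V(Y+w_t)-\nabla V(Y+\tilde w_t)| .
\]
With $w=\tilde w$, this shows that $\rho\mapsto\Law(Y_\cdot)$ is a contraction on short time intervals, which gives existence and uniqueness. For solutions we have $\W(\rho_t,\tilde\rho_t)\le\E|Y_t-\tilde Y_t|$, and Gronwall's lemma gives \eqref{stab}. Inserting \eqref{stab} in the differential inequality gives \eqref{stabpath}.
\end{proof}

The integral in \eqref{stab} involves only the solution $Y$. It shows that $S_t(\mu,\cdot)$ is continuous when $\mu$ has compact support. Since $S_t$ is $e^{Lt}$-Lipschitz in $\mu$, it is jointly continuous. By uniqueness, $\mu_t=S_t(\mu,\sigma_0B^0)$ is the conditional law in \eqref{MV}, and $S_{s+t}(\mu,w)=S_t(S_s(\mu,w),w_{s+\cdot}-w_s)$. Thus
\[
P_t\varphi(\mu)=\int\varphi(S_t(\mu,w))\,\PP(\dd w)
\]
is a Markov semigroup on $\X$, and
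\begin{equation}\label{LipP}
\Lip(P_t\varphi)\le e^{Lt}\Lip\varphi,\qquad\osc(P_t\varphi)\le\osc\varphi .
\end{equation}

The next estimates are proved in Appendix~\ref{app:A}.

\begin{prop}\label{prop:apriori}
Assume \ref{A3}. Let $\mu,\tilde\mu\in\X$ and $w\in E$ with $\|w\|\le R$.
\begin{enumerate}[(i)]
\item We have $\ip{S_1(\mu,w)}{|x|}\le C(1+R)$, and $S_1(\mu,w)\in\K_{M(R)}$ for some $M(R)$. Moreover
\[
\D(S_1(\mu,w),S_1(\tilde\mu,w))\le C_R\W(\mu,\tilde\mu).
\]
\item If $\mu\in\K_M$, then $\sup_{t\le1}\ip{\rho_t}{e^{|x|}}\le C_{M,R}$.
\item For $t\in(0,1]$, $\rho_t$ has full support and $\ip{\rho_t}{e^{A|x|^2}}<\infty$ for every $A>0$.
\end{enumerate}
In addition:
\begin{enumerate}[(i),start=4]
\item For each $\eps>0$ there is a nonempty open set $O\subset E$ such that $\W(S_1(\mu,w),S_1(\tilde\mu,w))\le\eps$ for all $w\in O$ and all $\mu,\tilde\mu\in\X$.
\end{enumerate}
\end{prop}

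\subsection{Refined continuous dependence}
Assume \ref{A3}. Fix $z=(\mu,w)\in\K_M\times E$ with $\|w\|\le R$, and let $\rho$ solve \eqref{Y}. Set
\[
\mathcal L_t=\frac{\sigma^2}2\Delta+b_t\cdot\nabla,\qquad
\mathcal N_t\psi(y)=\int K(x-y)\cdot\nabla\psi(x)\,\rho_t(\dd x).
\]
For Lipschitz $f$, the adjoint of the linearised equation is
\begin{equation}\label{adj}
\partial_t\psi+\mathcal L_t\psi+\mathcal N_t\psi=0\quad\text{on }[0,1)\times\R^d,\qquad\psi_1=f .
\end{equation}
We write $\psi^{z,f}$ for its solution and define the \emph{observation}
\begin{equation}\label{obs}
o^{z,f}(t)=\int\nabla^2V(x+w_t)\,\nabla\psi^{z,f}_t(x)\,\rho_t(\dd x)\in\R^d .
\end{equation}
Both are linear in $f$. Below, $(\cdot,\cdot)$ is the scalar product of $L^2=L^2(0,1;\R^d)$.

\begin{lem}\label{lem:adj}
For $f\in\F$, problem \eqref{adj} has a unique classical solution that is continuous up to $t=1$ and uniformly Lipschitz in space. It satisfies $\Lip\psi_t\le e^L$. For each $k\ge0$ there is $n_k$ such that, for all $\delta>0$,
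\begin{equation}\label{polybound}
|\nabla^k\psi_t(x)|+|\partial_t\nabla^k\psi_t(x)|\le C_{k,\delta,M,R}(1+|x|)^{n_k},\qquad t\le1-\delta .
\end{equation}
The map $(z,f)\mapsto(\psi_0^{z,f},o^{z,f})$ is continuous on $\K_M\times E\times\F$, for the seminorm $\|\cdot\|_*$ and the norm of $L^2$.
\end{lem}

\begin{proof}
We use the interior estimate for the heat operator. If $\partial_tu+\frac{\sigma^2}2\Delta u+b\cdot\nabla u=g$ in $[0,1)\times B_1$, and $b,g$ are bounded together with their spatial derivatives up to order $k$, then $|\nabla^ku|\le C(1+\sup|u|)$ in $[0,\frac12)\times B_{1/2}$. The constant depends only on these bounds. This follows by localisation and the heat kernel estimates, and it requires no regularity in time.

Let $\mathsf T_{s,t}$ be the transition operators of the diffusion with generator $\mathcal L_t$. By It\^o's formula, a solution satisfies
\begin{equation}\label{duhamel}
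\psi_s=\mathsf T_{s,1}f+\int_s^1\mathsf T_{s,t}\,\mathcal N_t\psi_t\,\dd t .
\end{equation}
Conversely, for a given source that is smooth in space, the right-hand side is a classical solution. This is seen by truncating the drift and passing to the limit with the interior estimate. We have
\[
\Lip(\mathsf T_{s,t}g)\le e^{(\kappa+\Lambda)(t-s)}\Lip g,\qquad\Lip(\mathcal N_t\psi)\le\Lambda\Lip\psi ,
\]
and all higher derivatives of $\mathcal N_t\psi$ are bounded by multiples of $\Lip\psi$. Picard iteration therefore gives a unique solution of \eqref{duhamel}, with $\Lip\psi_s\le e^{L(1-s)}$. Since $|b_t(x)|\le C(1+|x|)^{p-1}$, formula \eqref{duhamel} also gives
\begin{equation}\label{terminal}
|\psi_s(x)-f(x)|\le C_{M,R}(1+|x|)^{p-1}\sqrt{1-s}.
\end{equation}
On a parabolic cylinder at $(t,x)$ of radius $c_\delta(1+|x|)^{1-p}$, the rescaled drift and source are bounded with all spatial derivatives. The interior estimate bounds $\nabla^k\psi$ polynomially. The equation then bounds $\partial_t\nabla^k\psi$, which proves \eqref{polybound}.

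Let $(z_n,f_n)\to(z,f)$. By \eqref{stab} and Proposition~\ref{prop:apriori}(ii), $\rho^n\to\rho$ in $C([0,1];\X)$ with bounded exponential moments. By \eqref{polybound}, every subsequence of $\psi^{z_n,f_n}$ has a further subsequence that converges locally uniformly on $[0,1)\times\R^d$ with all spatial derivatives. The limit solves \eqref{adj}, with terminal value $f$ by \eqref{terminal}, so it equals $\psi^{z,f}$. The gradients are bounded by $e^L$. Hence their locally uniform convergence implies both claimed convergences.
\end{proof}

The following expansion uses the adjoint equation along only one of the two solutions.

\begin{prop}\label{prop:expansion}
Let $z=(\mu,w)$ be as above, $\tilde\mu\in\K_M$, and $h\in C_c^\infty((0,1);\R^d)$. Suppose that $r=\W(\mu,\tilde\mu)+\|h\|\le1$. Then, for every $\delta\in(0,1)$,
\[
\W\big(S_1(\mu,w),S_1(\tilde\mu,w+h)\big)\le\sup_{f\in\F}\big|\ip{\tilde\mu-\mu}{\psi_0^{z,f}}-(h,o^{z,f})\big|+C_{M,R}\,\delta r+C_{M,R,\delta}\,r^{3/2}.
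\]
\end{prop}

\begin{proof}
Let $\tilde\rho$ solve \eqref{Y} with data $(\tilde\mu,w+h)$. Since $h_1=0$, the left-hand side equals $\W(\rho_1,\tilde\rho_1)$. Couple the two solutions as in Proposition~\ref{prop:stab}. Their moments are bounded by Proposition~\ref{prop:apriori}(ii), so $\E|Y_t-\tilde Y_t|\le Cr$.

Put $\eta_t=\tilde\rho_t-\rho_t$ and $\psi=\psi^{z,f}$. Note that $\ip{\eta_t}{\mathcal N_t\psi_t}=\ip{\rho_t}{(K*\eta_t)\cdot\nabla\psi_t}$. It\^o's formula and \eqref{adj} give
\[
\frac{\dd}{\dd t}\ip{\eta_t}{\psi_t}=\ip{\eta_t}{(K*\eta_t)\cdot\nabla\psi_t}-\big\langle\tilde\rho_t,\big(\nabla V(\cdot+w_t+h_t)-\nabla V(\cdot+w_t)\big)\cdot\nabla\psi_t\big\rangle .
\]
By Taylor's formula,
\[
\ip{\eta_1}f=\ip{\eta_0}{\psi_0}-(h,o^{z,f})+\int_0^1\ip{\eta_t}{F_t}\,\dd t+O(r^2),\qquad
F_t=\big(K*\eta_t-\nabla^2V(\cdot+w_t)h_t\big)\cdot\nabla\psi_t .
\]
By \ref{A2}, $|K*\eta_t|+|\nabla K*\eta_t|\le Cr$. So $|F_t(x)|\le Cr(1+|x|)^{p-2}$, and the interval $[1-\delta,1]$ contributes at most $C\delta r$. For $t\le1-\delta$, \eqref{polybound} gives $|\nabla F_t(x)|\le C_\delta r(1+|x|)^n$ for some $n$. By the Cauchy--Schwarz inequality and the moment bounds,
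\[
|\ip{\eta_t}{F_t}|\le C_\delta r\,\E\big[|Y_t-\tilde Y_t|(1+|Y_t|+|\tilde Y_t|)^n\big]\le C_\delta r\,(\E|Y_t-\tilde Y_t|)^{1/2}\le C_\delta r^{3/2}.
\]
Taking the supremum over $f\in\F$ concludes the proof.
\end{proof}

\section{Uniqueness and asymptotic stability: linear interactions}\label{sec:linear}

Let $U(\mu)=\ip\mu{\sqrt{1+|x|^2}}$.

\begin{thm}\label{th:linear}
Assume \ref{A1} and let $K(z)=-Jz$ with $J\ge0$. Then $(P_t)$ has a unique invariant probability measure $\pi$. There are $C,\gamma>0$ such that, for all bounded Lipschitz $\varphi$, all $\mu\in\X$ and all $t\ge0$,
\[
|P_t\varphi(\mu)-\pi(\varphi)|\le Ce^{-\gamma t}U(\mu)^{1/2}(\osc\varphi+\Lip\varphi).
\]
\end{thm}

\subsection{The abstract result in \cite{HMS}}
For a cost $\mathsf d$, let $\mathcal W_{\mathsf d}$ be the corresponding optimal transport cost between probability measures. We use the following case of \cite[Theorem 4.8]{HMS}.

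\begin{thm}\label{th:HMS}
Let $(P_t)$ be a Markov semigroup on a Polish space. Let $U\ge0$ be continuous with $P_tU\le C_Ue^{-\gamma_Ut}U+K_U$ for all $t\ge0$, where $\gamma_U>0$. Let $\mathsf d\le1$ be a continuous metric. Suppose there are $t_0>0$ and $\theta<1$ such that
\[
\mathcal W_{\mathsf d}(\delta_xP_{t_0},\delta_yP_{t_0})\le\theta\,\mathsf d(x,y)
\]
whenever $\mathsf d(x,y)<1$ or $\max\{U(x),U(y)\}\le4K_U$. Put $\tilde{\mathsf d}(x,y)=\sqrt{\mathsf d(x,y)(1+U(x)+U(y))}$. Then there is $T>0$ such that $\mathcal W_{\tilde{\mathsf d}}(\lambda P_T,\lambda'P_T)\le\frac12\mathcal W_{\tilde{\mathsf d}}(\lambda,\lambda')$ for all probability measures $\lambda,\lambda'$.
\end{thm}

\subsection{The Foias--Prodi estimate}
Let $\mu_t=S_t(\mu,w)$, with mean $\bar x_t$. Given $\tilde\mu\in\X$, the \emph{nudged equation} is
\begin{equation}\label{nudged}
\tilde X_t=\tilde X_0-\int_0^t\big[\nabla V(\tilde X_s)+J(\tilde X_s-\bar x_s)\big]\dd s+\sigma B_t+w_t,\qquad\Law(\tilde X_0)=\tilde\mu .
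\end{equation}
Let $\tilde\mu_t=\Law(\tilde X_t)$, with mean $\tilde x_t$. By uniqueness,
\begin{equation}\label{shift}
\tilde\mu_t=S_t(\tilde\mu,w+h),\qquad h_t=J\int_0^t(\bar x_s-\tilde x_s)\,\dd s .
\end{equation}

\begin{prop}\label{prop:FPlinear}
There are $C,\gamma>0$, independent of $w$, such that $\W(\mu_t,\tilde\mu_t)\le Ce^{-\gamma t}\W(\mu,\tilde\mu)$ for all $t\ge0$.
\end{prop}

\begin{proof}
The processes $X-w$ and $\tilde X-w$ solve the same SDE with a given time-dependent drift. As in \cite{Ebe}, we couple their Brownian motions by reflection until they meet. Up to that time their distance satisfies $\dd r\le k(r)\,\dd t+2\sigma\,\dd\beta$. Here $\beta$ is a real Brownian motion, $k(r)=\kappa r$ for $r\le R_0$, and $k(r)=-\kappa_0r$ for $r>R_0$. Let
\[
g(r)=1-e^{-\theta r}+\eps r,\qquad\theta=\kappa R_0/\sigma^2,\qquad\eps=\tfrac12\theta e^{-\theta R_0}.
\]
Then $2\sigma^2g''+kg'$ is at most $-\frac12\sigma^2\theta^2e^{-\theta R_0}$ on $[0,R_0]$, and at most $-\kappa_0\eps r$ beyond $R_0$. Since $\eps r\le g(r)\le(\theta+\eps)r$, it is at most $-\gamma g$ for some $\gamma>0$. It\^o's formula gives $\E g(r_t)\le e^{-\gamma t}\E g(r_0)$, and the claim follows.
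\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:linear}]
Let $w$ have law $\PP$ and put $r=\W(\mu,\tilde\mu)$. The shift in \eqref{shift} is adapted, and $|\dot h_t|\le CJe^{-\gamma t}r$. By Girsanov's theorem, the relative entropy of $\Law(w+h)$ with respect to $\PP$ is at most $Cr^2$ (see \cite[Appendix A]{BKS}). The Pinsker and Bretagnolle--Huber inequalities then give
\begin{equation}\label{linbound}
|P_t\varphi(\mu)-P_t\varphi(\tilde\mu)|\le Ce^{-\gamma t}r\Lip\varphi+\min\big\{Cr,\,1-\tfrac12e^{-Cr^2}\big\}\osc\varphi .
\end{equation}

Next we apply It\^o's formula to $u(x)=\sqrt{1+|x|^2}$ in \eqref{MV}. By convexity of $u$,
\[
\int\nabla u(x)\cdot(x-\bar x_t)\,\mu_t(\dd x)=\frac12\iint(\nabla u(x)-\nabla u(y))\cdot(x-y)\,\mu_t(\dd x)\mu_t(\dd y)\ge0 .
\]
Also $\nabla u\cdot\nabla V\ge\kappa_0u-C$. Hence $P_tU\le e^{-\kappa_0t}U+K_U$ for some $K_U$.

Take $\mathsf d=\min\{1,N\W\}$. By Kantorovich duality, $\mathcal W_{\mathsf d}$ is computed with test functions satisfying $\osc\varphi\le1$ and $\Lip\varphi\le N$. If $\mathsf d(\mu,\tilde\mu)<1$, the right-hand side of \eqref{linbound} is at most $(Ce^{-\gamma t}+C/N)\,\mathsf d(\mu,\tilde\mu)$. If $U(\mu),U(\tilde\mu)\le4K_U$, then $r\le8K_U$, and it is at most $CNe^{-\gamma t}+1-c$ with $c>0$ independent of $N$ and $t$. We choose first $N$ and then $t_0$ large, so that Theorem~\ref{th:HMS} applies.

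As $\mathsf d\le\tilde{\mathsf d}$, the sequence $\delta_\mu P_{kT}$ is Cauchy for the complete metric $\mathcal W_{\mathsf d}$. Its limit $\pi$ does not depend on $\mu$, and $\mathcal W_{\mathsf d}(\delta_\mu P_{kT},\pi)\le C2^{-k}U(\mu)^{1/2}$. By \eqref{LipP}, $\pi$ is the unique invariant measure of $P_T$. Since $\pi P_t$ is also invariant for $P_T$, it equals $\pi$. The estimate at intermediate times follows from \eqref{LipP}.
\end{proof}

\section{Uniqueness and asymptotic stability: general interactions}\label{sec:general}

Our main result is the following.

\begin{thm}\label{th:main}
Assume \ref{A1}--\ref{A4}. Then $(P_t)$ has a unique invariant probability measure $\pi$. There are $C,\gamma>0$ such that, for every Lipschitz $\varphi:\X\to\R$ and every $t\ge1$,
\[
\sup_{\mu\in\X}|P_t\varphi(\mu)-\pi(\varphi)|+\Lip(P_t\varphi)\le Ce^{-\gamma t}\Lip\varphi .
\]
\end{thm}

The proof has three steps. Proposition~\ref{prop:hormander} shows that the observation \eqref{obs} determines $\nabla\psi_0$. Proposition~\ref{prop:FP} turns this into a Foias--Prodi estimate in expected value. Finally we combine it with the a priori estimates. We assume \ref{A1}--\ref{A4} throughout this section.

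\subsection{Nondegeneracy of the observation}
Call $w\in E$ \emph{rough} if, for every rational $t\in(0,1)$, each basis vector $e_i$ is a limit point of the sequence $\sqrt n\,(w_{t+1/n}-w_t)$. Almost every path is rough. Indeed, the event that this sequence visits a given ball infinitely often has positive probability by Brownian scaling, and hence probability one by Blumenthal's law.

\begin{lem}\label{lem:rough}
Let $w$ be rough, and let $G(t,y)=\sum_\alpha a_\alpha(t)y^\alpha$ be a polynomial in $y\in\R^d$ with coefficients in $C^1(0,1)$. If $G(t,w_t)=0$ on $(0,1)$, then all the $a_\alpha$ vanish.
\end{lem}

\begin{proof}
For rational $t$ and $s=t+1/n$ we have
\[
0=\nabla_yG(t,w_t)\cdot(w_s-w_t)+O\big(n^{-1}+|w_s-w_t|^2\big).
\]
Multiplying by $\sqrt n$ and passing to the limit along suitable subsequences gives $\nabla_yG(t,w_t)=0$. By continuity this holds for all $t$. Repeating the argument, all $y$-derivatives of $G(t,\cdot)$ vanish at $w_t$.
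\end{proof}

\begin{prop}\label{prop:hormander}
Let $z=(\mu,w)\in\K_M\times E$ with $w$ rough, and let $f\in\F$. If $o^{z,f}=0$, then $\nabla\psi^{z,f}_0=0$.
\end{prop}

\begin{proof}
Write $\psi=\psi^{z,f}$. We divide the proof into steps.

\emph{Step 1: observables.} An \emph{observable} is a finite sum of expressions
\[
\Phi(\psi,\rho)=\int k(x_0,\dots,x_n)\,\partial^\beta\psi(x_0)\,\rho(\dd x_0)\cdots\rho(\dd x_n),
\]
where $k$ is smooth and each of its derivatives has polynomial growth. Call $\Phi$ \emph{null} if $\Phi(\psi_t,\rho_t)=0$ for all $t\in(0,1)$. For a polynomial vector field $\mathsf v$, define the observable
\[
\mathcal D_{\mathsf v}\Phi=\int\Big[\sum_{i=0}^n\mathsf v(x_i)\cdot\nabla_{x_i}\big(k\,\partial^\beta\psi(x_0)\big)-k\,\partial^\beta(\mathsf v\cdot\nabla\psi)(x_0)\Big]\dd\rho^{\otimes(n+1)} .
\]
This is the derivative of $\Phi$ when $\psi$ and $\rho$ are both transported by $\mathsf v$.

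By \eqref{polybound} and Proposition~\ref{prop:apriori}(ii), we may apply It\^o's formula to independent copies of $Y$. With $\mathcal L_t^{(i)}$ acting on $x_i$, it gives
\[
\frac{\dd}{\dd t}\Phi(\psi_t,\rho_t)=\int\Big[\sum_i\mathcal L^{(i)}_t\big(k\,\partial^\beta\psi_t(x_0)\big)-k\,\partial^\beta(\mathcal L_t\psi_t+\mathcal N_t\psi_t)(x_0)\Big]\dd\rho_t^{\otimes(n+1)} .
\]
Let $\mathcal D_0\Phi$ be the right-hand side with $w_t$ replaced by $0$ in $\mathcal L_t$. It is an observable, because the terms with $K*\rho$ and $\mathcal N$ only add one integration variable. Put $\mathsf v_\alpha=\partial^\alpha\nabla V$ and expand $\nabla V(x+w_t)$ in powers of $w_t$. We obtain
\begin{equation}\label{deriv}
\frac{\dd}{\dd t}\Phi=\mathcal D_0\Phi-\sum_{|\alpha|\ge1}\frac{w_t^\alpha}{\alpha!}\,\mathcal D_{\mathsf v_\alpha}\Phi .
\end{equation}
In particular, every observable is $C^1$ along the trajectory. Lemma~\ref{lem:rough} therefore applies to the right-hand side of \eqref{deriv}. It shows that if $\Phi$ is null, then so are $\mathcal D_0\Phi$ and $\mathcal D_{\mathsf v_\alpha}\Phi$ for all $|\alpha|\ge1$.

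\emph{Step 2: brackets.} Let $\Phi_{\mathsf u}=\int\mathsf u\cdot\nabla\psi\,\dd\rho$ for a polynomial field $\mathsf u$. Then $\mathcal D_{\mathsf v}\Phi_{\mathsf u}=\Phi_{[\mathsf v,\mathsf u]}$. The $j$-th component of the observation is
\[
o_j^{z,f}(t)=\sum_\alpha\frac{w_t^\alpha}{\alpha!}\,\Phi_{\partial_j\mathsf v_\alpha}(\psi_t,\rho_t).
\]
By Lemma~\ref{lem:rough}, $\Phi_{\mathsf v_\alpha}$ is null for all $|\alpha|\ge1$. By Step 1, $\Phi_{\mathsf u}$ is then null for every $\mathsf u$ in the Lie algebra generated by these fields. If $(d,p)\ne(1,4)$, Lemma~\ref{lem:Lie} shows that this covers all polynomial fields.

\emph{Step 3: the case $(d,p)=(1,4)$.} Here the $\mathsf v_\alpha$ with $\alpha\ge1$ span the fields $\partial,x\partial,x^2\partial$. We compute $\mathcal D_0\Phi_{x\partial}$ using
\[
[\partial^2,x\partial]=2\partial^2,\qquad[b\,\partial,x\partial]=(b-xb')\partial,\qquad(\mathcal N\psi)'(y)=-\int K'(x-y)\psi'(x)\,\rho(\dd x).
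\]
The polynomial $xV''-V'-8ax^3$ has degree at most two, so its contribution is null. It follows that
\[
\Psi=\sigma^2\int\psi''\,\dd\rho+8a\,\Phi_{x^3\partial}+\iint K_1(x-y)\,\psi'(x)\,\rho(\dd x)\rho(\dd y),\qquad K_1(\zeta)=K(\zeta)-\zeta K'(\zeta),
\]
is null. By Step 1, so is $\mathcal D_{x\partial}^n\Psi$ for every $n$.

Fix $t\in(0,1)$. For $\lambda>0$, evaluate $\Psi$ at $\psi_t(\cdot/\lambda)$ and at the image of $\rho_t$ under $x\mapsto\lambda x$. The result is
\[
H(\lambda)=\frac{\sigma^2}{\lambda^2}\int\psi_t''\,\dd\rho_t+8a\lambda^2\,\Phi_{x^3\partial}(\psi_t,\rho_t)+\frac1\lambda\iint K_1(\lambda(x-y))\,\psi_t'(x)\,\rho_t(\dd x)\rho_t(\dd y).
\]
Since $x\partial$ generates the dilations, $(\lambda\partial_\lambda)^nH(1)=\mathcal D^n_{x\partial}\Psi(\psi_t,\rho_t)=0$ for all $n\ge0$.

By \ref{A4} and the Gaussian moments in Proposition~\ref{prop:apriori}(iii), the function
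\[
\lambda\mapsto\frac1\lambda\iint K(\lambda(x-y))\,\psi'_t(x)\,\rho_t(\dd x)\rho_t(\dd y)
\]
is holomorphic in a sector around $(0,\infty)$. The last term of $H$ is $-\lambda\partial_\lambda$ applied to this function. So $H$ is holomorphic in the sector and vanishes identically. On the real line $|K_1(\zeta)|\le C(1+|\zeta|)$, so the last term of $H$ stays bounded as $\lambda\to\infty$. Dividing by $\lambda^2$, we find that $\Phi_{x^3\partial}$ is null. Finally $[x^2\partial,x^n\partial]=(n-2)x^{n+1}\partial$, so $\Phi_{\mathsf u}$ is null for all polynomial $\mathsf u$ in this case too.

\emph{Step 4: conclusion.} For $t\in(0,1)$, all moments of the vector measure $\nabla\psi_t\,\rho_t$ vanish. Its Fourier transform is entire by Proposition~\ref{prop:apriori}(iii), so the measure is zero. As $\rho_t$ has full support, $\nabla\psi_t=0$. We conclude by letting $t\to0$.
\end{proof}

\subsection{Foias--Prodi estimates in expected value}
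We first construct the controls. Let $\mathcal B$ be the set of linear functionals $\ell$ on $\{\psi\in C^1(\R^d):\|\psi\|_*<\infty\}$ such that $|\ell(\psi)|\le\|\psi\|_*$.

\begin{lem}\label{lem:control}
Let $z_0=(\mu_0,w^0)\in\K_M\times E$ with $w^0$ rough, and let $\eps>0$. There are an open neighbourhood $O$ of $z_0$ in $\K_M\times E$ and a finite set $\mathcal H\subset C_c^\infty((0,1);\R^d)$ with the following property. For every $\ell\in\mathcal B$ there is $h\in\mathcal H$ such that
\[
\sup_{z\in O}\ \sup_{f\in\F}\ \big|\ell(\psi_0^{z,f})-(h,o^{z,f})\big|\le3\eps .
\]
\end{lem}

\begin{proof}
We claim that there is $C_0$ such that, for all Lipschitz $f$ with $f(0)=0$,
\begin{equation}\label{observability}
\|\psi_0^{z_0,f}\|_*\le\eps\Lip f+C_0\|o^{z_0,f}\|_{L^2}.
\end{equation}
Otherwise there are $f_n\in\F$ with $\|\psi_0^{z_0,f_n}\|_*>\eps+n\|o^{z_0,f_n}\|_{L^2}$. By Lemma~\ref{lem:adj}, a limit point $f\in\F$ satisfies $o^{z_0,f}=0$ and $\|\psi_0^{z_0,f}\|_*\ge\eps$. This contradicts Proposition~\ref{prop:hormander}.

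Let $\ell\in\mathcal B$. By \eqref{observability}, the functional $(f,o^{z_0,f})\mapsto\ell(\psi_0^{z_0,f})$ has norm at most one for the norm $\eps\Lip f+C_0\|g\|_{L^2}$ on pairs $(f,g)$. Extending it to all pairs by the Hahn--Banach theorem, we find $h\in L^2$ with $\|h\|_{L^2}\le C_0$ and
\[
|\ell(\psi_0^{z_0,f})-(h,o^{z_0,f})|\le\eps\qquad\text{for all }f\in\F .
\]
The set $\{o^{z_0,f}:f\in\F\}$ is compact in $L^2$. Hence the ball of radius $C_0$ is totally bounded for the seminorm $h\mapsto\sup_{f\in\F}|(h,o^{z_0,f})|$. At the cost of a second $\eps$, we may thus take $h$ in a finite subset $\mathcal H$ of $C_c^\infty$ that does not depend on $\ell$. By Lemma~\ref{lem:adj} and the compactness of $\F$, replacing $z_0$ by a nearby $z$ costs at most a third $\eps$, uniformly in $\ell$, $h\in\mathcal H$ and $f\in\F$.
\end{proof}

\begin{prop}[Foias--Prodi estimate]\label{prop:FP}
For all $M,\eps>0$ there are $r_0,C>0$ with the following property. If $\mu,\tilde\mu\in\K_M$ and $r=\D(\mu,\tilde\mu)\le r_0$, then there is a pair $(w,\tilde w)$ of random paths in $E$ such that $\Law(w)=\PP$ and
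\[
\E\,\W\big(S_1(\mu,w),S_1(\tilde\mu,\tilde w)\big)\le\eps r,\qquad\|\Law(\tilde w)-\PP\|_{TV}\le Cr .
\]
\end{prop}

\begin{proof}
Let $\eps'=\eps/(4+e^L)$. Choose a compact set $\Gamma\subset E$ of rough paths with $\PP(\Gamma)\ge1-\eps'$. Cover the compact set $\K_M\times\Gamma$ by finitely many neighbourhoods $O_1,\dots,O_m$ given by Lemma~\ref{lem:control} for $\eps'$, with finite sets $\mathcal H_1,\dots,\mathcal H_m$. We may assume that $\|w\|\le R$ on all the $O_j$, for some $R$.

Choose Lipschitz functions $\chi_1,\dots,\chi_m\ge0$ on $\K_M\times E$ such that $\chi_j=0$ outside $O_j$, and $\sum_j\chi_j\le1$ with equality on $\K_M\times\Gamma$. Put $\chi_0=1-\sum_{j\ge1}\chi_j$. None of these objects depends on $\mu$ or $\tilde\mu$.

We may assume $r>0$. Then $\ell=(\tilde\mu-\mu)/r$ belongs to $\mathcal B$. Let $h_j\in\mathcal H_j$ be the controls that Lemma~\ref{lem:control} assigns to $\ell$, and let $h_0=0$. Draw $w$ with law $\PP$. Given $w$, draw an index $j\in\{0,\dots,m\}$ with probability $\chi_j(\mu,w)$, and set $\tilde w=w+rh_j$.

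If $j\ge1$, then $(\mu,w)\in O_j$. Proposition~\ref{prop:expansion} gives
\[
\W\big(S_1(\mu,w),S_1(\tilde\mu,\tilde w)\big)\le3\eps'r+C\delta r+C_\delta r^{3/2}.
\]
Here the constants depend only on $M$, $R$ and the finite sets $\mathcal H_j$. Choosing $\delta$ and then $r_0$ small makes the right-hand side at most $4\eps'r$. The event $j=0$ has probability at most $\eps'$, and on it the distance is at most $e^Lr$ by \eqref{stab}. This proves the first estimate.

By the Cameron--Martin theorem, the density of $\Law(\tilde w)$ with respect to $\PP$ is
\[
\sum_{j=0}^m\chi_j(\mu,w-rh_j)\,\mathcal E_j(w),\qquad
\mathcal E_j(w)=\exp\Big(\frac r{\sigma_0^2}\int_0^1\dot h_j\cdot\dd w-\frac{r^2}{2\sigma_0^2}\|\dot h_j\|_{L^2}^2\Big).
\]
We have $\|\mathcal E_j-1\|_{L^2(\PP)}\le Cr$ and $|\chi_j(\mu,w-rh_j)-\chi_j(\mu,w)|\le Cr$. Since $\sum_{j=0}^m\chi_j=1$, the density is within $Cr$ of $1$ in $L^1(\PP)$.
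\end{proof}

\subsection{Uniqueness and asymptotic stability}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\varphi$ be bounded and Lipschitz. By Proposition~\ref{prop:FP}, for all $M,\eps>0$ and all $\mu,\tilde\mu\in\K_M$,
\begin{equation}\label{onestep}
|P_1\varphi(\mu)-P_1\varphi(\tilde\mu)|\le\big(\eps\Lip\varphi+C_{M,\eps}\osc\varphi\big)\,\D(\mu,\tilde\mu).
\end{equation}
For $\D(\mu,\tilde\mu)>r_0$ this is trivial once $C_{M,\eps}\ge1/r_0$.

Choose $R$ with $e^{2L}\,\PP(\|w\|>R)\le\frac14$. Let $M(R)$ and $C_R$ be as in Proposition~\ref{prop:apriori}(i), and take $\eps=1/(4C_R)$. For arbitrary $\mu,\tilde\mu\in\X$, write
\[
P_2\varphi(\mu)-P_2\varphi(\tilde\mu)=\int\big[P_1\varphi(S_1(\mu,w))-P_1\varphi(S_1(\tilde\mu,w))\big]\,\PP(\dd w).
\]
We use \eqref{onestep} on $\{\|w\|\le R\}$, and \eqref{stab} with \eqref{LipP} on its complement. This gives, for some $C_1>0$,
\begin{equation}\label{DF}
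\Lip(P_2\varphi)\le\tfrac12\Lip\varphi+C_1\osc\varphi .
\end{equation}

Apply Proposition~\ref{prop:apriori}(iv) with $\eps=1/(8C_1)$. The open set it provides has $\PP$-measure $\eta>0$, so
\begin{equation}\label{small}
\osc(P_2\varphi)\le\osc(P_1\varphi)\le(1-\eta)\osc\varphi+\frac{\eta}{8C_1}\Lip\varphi .
\end{equation}
Let $[\varphi]=\max\{\osc\varphi,\Lip\varphi/(4C_1)\}$. Then \eqref{DF} and \eqref{small} give
\[
[P_2\varphi]\le\max\{\tfrac34,1-\tfrac\eta2\}\,[\varphi].
\]

If $\varphi$ is merely Lipschitz, then $[P_1\varphi]\le C\Lip\varphi$ by \eqref{LipP} and the first moment bound in Proposition~\ref{prop:apriori}(i). Iterating, and using \eqref{LipP} for intermediate times, we obtain
\[
\osc(P_t\varphi)+\Lip(P_t\varphi)\le Ce^{-\gamma t}\Lip\varphi,\qquad t\ge1 .
\]
For all $s\ge0$ and $\mu,\tilde\mu\in\X$ we have $|P_{t+s}\varphi(\mu)-P_t\varphi(\tilde\mu)|\le\osc(P_t\varphi)$. Hence $\delta_\mu P_t$ is Cauchy in the complete $1$-Wasserstein space over $\X$. Its limit $\pi$ does not depend on $\mu$ and satisfies the stated estimate. It is invariant by \eqref{LipP}. If $\pi'$ is any invariant measure, then $\pi'(\varphi)=\pi'(P_t\varphi)\to\pi(\varphi)$ for bounded Lipschitz $\varphi$, so $\pi'=\pi$.
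\end{proof}

\begin{remark}
The constants in Theorem~\ref{th:main} come from a compactness argument and are not explicit. We do not know whether \ref{A4} can be removed. The theorem also does not cover non-polynomial potentials, non-radial leading terms, or $\sigma=0$.
\end{remark}

\section{The particle system and the quadratic case}\label{sec:further}

\subsection{Relaxation of the empirical measure}
Let $\mu^n_t=\frac1n\sum_i\delta_{X^i_t}$ be the empirical measure of \eqref{particles}.

\begin{cor}\label{cor:particles}
Assume \ref{A1}--\ref{A4}. For every $n$, every deterministic initial configuration, every Lipschitz $\varphi$ and every $t\ge2$,
\[
|\E\varphi(\mu^n_t)-\pi(\varphi)|\le C\big(e^{-\gamma t}+n^{-1/(2d+4)}\big)\Lip\varphi ,
\]
where $C$ and $\gamma$ depend neither on $n$ nor on the initial configuration.
\end{cor}

\begin{proof}
By It\^o's formula and Jensen's inequality, $y(t)=\E\ip{\mu^n_t}{|x|^2}$ satisfies $\dot y\le-cy^{p/2}+C$. Hence $y(t)\le C$ for $t\ge1$. The same differential inequality holds for \eqref{MV}.

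We first estimate the error over one unit of time. Let $w=\sigma_0B^0$ and $\mu_t=S_t(\mu_0^n,w)$. Let $\bar X^i$ solve \eqref{particles} from the same initial point, with the interaction replaced by $K*\mu_t(\bar X^i)$. Let $\bar\mu^n_t$ be the empirical measure of the $\bar X^i_t$. As in Proposition~\ref{prop:stab},
\[
\W(\mu^n_1,\mu_1)\le\W(\bar\mu^n_1,\mu_1)+C\int_0^1\W(\bar\mu^n_t,\mu_t)\,\dd t .
\]
Given $w$, the $\bar X^i_t$ are independent and the average of their laws is $\mu_t$. So $\bar\mu^n_t(Q)$ has conditional mean $\mu_t(Q)$ and conditional variance at most $\mu_t(Q)/n$, for every Borel set $Q$. For $A\ge1$, cut $[-A,A]^d$ into $O(A^{2d})$ cubes $Q$ of side at most $1/A$. Then
\[
\W(\bar\mu^n_t,\mu_t)\le\frac CA\big(1+\ip{\bar\mu_t^n+\mu_t}{|x|^2}\big)+CA\sum_Q|\bar\mu^n_t(Q)-\mu_t(Q)| .
\]
The sum has expectation at most $CA^dn^{-1/2}$. With $A=n^{1/(2d+4)}$ we obtain
\begin{equation}\label{chaos}
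\E\,\W\big(\mu^n_1,S_1(\mu^n_0,w)\big)\le Cn^{-1/(2d+4)}\big(1+\ip{\mu^n_0}{|x|^2}\big).
\end{equation}

Write $t=s+k$ with $s\in[1,2)$ and an integer $k\ge1$. Then
\[
\E\varphi(\mu^n_t)-\E P_k\varphi(\mu^n_s)=\sum_{j=0}^{k-1}\E\big[P_{k-j-1}\varphi(\mu^n_{s+j+1})-P_1P_{k-j-1}\varphi(\mu^n_{s+j})\big].
\]
By the Markov property, \eqref{chaos} and Theorem~\ref{th:main}, the $j$-th term is at most $Ce^{-\gamma(k-j-1)}n^{-1/(2d+4)}\Lip\varphi$ in absolute value. Finally $|P_k\varphi(\mu^n_s)-\pi(\varphi)|\le Ce^{-\gamma k}\Lip\varphi$.
\end{proof}

\subsection{Failure of uniqueness for quadratic potentials}
The condition $p\ge4$ in \ref{A3} cannot be relaxed to $p\ge2$.

\begin{prop}\label{prop:quadratic}
Let $V(x)=|x|^2/2$, $\sigma>0$ and $K(z)=-A\sin(z_1)e_1$. If $A$ is large enough, then for every $\sigma_0>0$ the semigroup $(P_t)$ has at least two invariant probability measures.
\end{prop}

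\begin{proof}
Let $\nu_r$ be the even probability density proportional to $\exp\big(2\sigma^{-2}(r\cos x_1-V(x))\big)$, and let $g(r)=\ip{\nu_r}{\cos x_1}$. Then $K*\nu_r=Ag(r)\nabla\cos x_1$. So $\nu_r$ is stationary for \eqref{MV} with $\sigma_0=0$ whenever $r=Ag(r)$. The function $g$ is continuous and tends to $\pm1$ as $r\to\pm\infty$. Hence, for large $A$, this equation has solutions $r_-<0<r_+$.

Let $Y^\pm$ be the corresponding stationary solutions with $\sigma_0=0$. Let $\xi$ be the stationary solution of $\dd\xi=-\xi\,\dd t+\sigma_0\,\dd B^0$, independent of $Y^\pm$. Since $\nabla V$ is linear, $Y^\pm+\xi$ solves \eqref{MV} conditionally on $\xi_0$, with $\mu_t=\nu_{r_\pm}(\cdot-\xi_t)$. The laws of these two random measures are invariant. They differ, because $\nu_{r_+}$ and $\nu_{r_-}$ are distinct and centred, and so are not translates of each other.
\end{proof}

For $V(x)=|x|^4$ and the same kernel, the first half of this proof gives two equilibria at $\sigma_0=0$ when $A$ is large. Theorem~\ref{th:main} gives a single invariant measure for every $\sigma_0>0$.

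\appendix

\section{A priori estimates}\label{app:A}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
We use the following comparison. If $y\ge0$ and $\dot y\le-cy^{p-1}+\Theta^{p-1}$ on $[s,t]$, then
\begin{equation}\label{ode}
y(t)\le C\Theta+\min\big\{y(s),\,C(t-s)^{-1/(p-2)}\big\}.
\end{equation}

\emph{Claims (i)--(iii).} Let $m_t=\E|Y_t|$. For fixed $s$, put $Z_t=Y_t-\sigma(B_t-B_s)$. We have $|K*\rho_t(y)|\le C(1+|y|+m_t)$. By \eqref{coercive} with $x=0$,
\begin{equation}\label{Zineq}
\frac{\dd}{\dd t}|Z_t|\le-c|Z_t|^{p-1}+C(1+R+|B_t-B_s|)^{p-1}+Cm_t .
\end{equation}
Take $s=0$ and then expectations. By Jensen's and Young's inequalities, $\zeta=\E|Z|$ satisfies $\dot\zeta\le-c\zeta^{p-1}+C(1+R)^{p-1}$. Therefore
\[
m_t\le C(1+R)+\min\{m_0,\,Ct^{-1/(p-2)}\}.
\]
Let $\beta_{s,t}=\sup_{u\in[s,t]}|B_u-B_s|$. Applying \eqref{ode} pathwise to \eqref{Zineq} gives
\begin{equation}\label{down}
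|Y_t|\le C\Big(1+R+\beta_{s,t}+\sup_{[s,t]}m\Big)+\min\big\{|Y_s|,\,C(t-s)^{-1/(p-2)}\big\},
\end{equation}
with $C$ independent of $s$ and $t$.

With $s=\frac12$ and $t=1$ we get $|Y_1|\le C(1+R+\beta_{1/2,1})$, whatever the initial law. This proves the first two assertions of (i). Together with \eqref{stabpath} and the independence of $B$ from the initial data, it also gives
\[
\D(S_1(\mu,w),S_1(\tilde\mu,w))\le C_R\,\E\big[(|Y_0-\tilde Y_0|+\W(\mu,\tilde\mu))(1+\beta_{1/2,1})\big]\le C_R\W(\mu,\tilde\mu).
\]
Taking $s=0$ in \eqref{down} gives (ii).

Given $A$ and $t>0$, choose $s<t$ so close to $t$ that $\exp(2AC^2\beta_{s,t}^2)$ is integrable. Then \eqref{down} gives the Gaussian moment in (iii). For fixed $\rho$ and $Y_0$, the map $B\mapsto Y_t$ is continuous on path space and onto $\R^d$. Since the Wiener measure has full support, so does $\rho_t$.

\emph{Claim (iv).} Let $\delta\in(0,1)$ and $A^{p-2}\ge\delta^{-1/2}$. Put
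\[
x_*=Ae_1,\qquad\bar w_t=(t-1+\delta)_+\nabla V(x_*),\qquad O=\{w:\|w-\bar w\|<\sqrt\delta\}.
\]
For $w\in O$ and $t\in[1-\delta,1]$, set $X=Y+w$, $e_t=\sigma(B_t-B_{1-\delta})+w_t-\bar w_t$ and $Z_t=X_t-x_*-e_t$. With $\mu_t=\Law(X_t)$,
\[
\dot Z=-\big(\nabla V(x_*+Z+e)-\nabla V(x_*)\big)+K*\mu_t(X).
\]
We have $|K*\mu_t(X_t)|\le C(1+|X_t-x_*|+\E|X_t-x_*|)$, as well as $\E|e_t|\le C\sqrt\delta$ and $\E|e_t|^{p-1}\le C$. By \eqref{coercive}, $\zeta=\E|Z|$ satisfies
\[
\dot\zeta\le-cA^{p-2}(\zeta-C_2\sqrt\delta)-c\zeta^{p-1},
\]
with constants independent of $A$, $\delta$ and $\mu$. Hence $y=(\zeta-C_2\sqrt\delta)_+$ satisfies $\dot y\le-cA^{p-2}y-cy^{p-1}$. We use the second term on the first half of the interval and the first term on the second half. This gives
\[
y(1)\le C\delta^{-1/(p-2)}e^{-cA^{p-2}\delta/2}.
\]
For $A$ large we conclude that $\W(S_1(\mu,w),\delta_{x_*})\le C\sqrt\delta$ for all $\mu\in\X$ and $w\in O$. It remains to take $\delta$ small.
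\end{proof}

\section{The Lie algebra of the potential}\label{app:B}

\begin{lem}\label{lem:Lie}
Assume \ref{A3} with $(d,p)\ne(1,4)$. The Lie algebra $\mathfrak g$ generated by the fields $\partial^\alpha\nabla V$, $|\alpha|\ge1$, contains all polynomial vector fields.
\end{lem}

\begin{proof}
If $d=1$, the generators span the fields of degree at most $p-2\ge4$. The identity $[x^2\partial,x^n\partial]=(n-2)x^{n+1}\partial$ gives the rest.

Let $d\ge2$. Assumption \ref{A3} is invariant under orthogonal changes of coordinates, so each statement below holds in every orthonormal frame. Write $x=(x_1,x')$. For $j=1,2,3$, the leading part of $\partial_1^{p-j}\nabla V$ is a positive multiple of $\nabla T_j$, where $T_j$ is the term of degree $j$ in the expansion of $|e_1+x|^p$. Explicitly,
\[
T_1=px_1,\qquad T_2=\frac p2\big(|x|^2+(p-2)x_1^2\big),\qquad T_3=c_1x_1^3+c_2x_1|x'|^2,
\]
with $c_1=\binom p3$ and $c_2=p(p-2)/2$.

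From $T_1$ we get all constant fields. From $T_2$ we get the linear fields with matrix $I+(p-2)\xi\otimes\xi$, for every unit vector $\xi$. These matrices span the symmetric matrices, whose commutators span the antisymmetric ones. So $\mathfrak g$ contains all affine fields, and therefore $\nabla T_3\in\mathfrak g$.

Decompose $\nabla T_3$ into joint eigenvectors of the commuting operators $[x_i\partial_i,\cdot\,]$. Each component lies in $\mathfrak g$. We obtain $x_j^2\partial_1\in\mathfrak g$ for $j\ge2$, and
\begin{equation}\label{zfield}
3c_1x_1^2\partial_1+2c_2\sum_{j\ge2}x_1x_j\partial_j\in\mathfrak g .
\end{equation}
By symmetry, $x_i^2\partial_j\in\mathfrak g$ whenever $i\ne j$. Hence, for $j\ge2$,
\[
[x_j\partial_1,x_1^2\partial_j]=2x_1x_j\partial_j-x_1^2\partial_1\in\mathfrak g .
\]
Subtracting $c_2$ times these fields from \eqref{zfield} leaves $(3c_1+(d-1)c_2)\,x_1^2\partial_1$. Thus $x_i^2\partial_i$ and $x_ix_j\partial_j$ belong to $\mathfrak g$ for all $i,j$.

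For $j\ge2$, the identity $[x_1^2\partial_1,x_1^n\partial_j]=nx_1^{n+1}\partial_j$ gives $x_1^n\partial_j\in\mathfrak g$ for all $n$. Next,
\[
[x_1^n\partial_2,x_1x_2\partial_1]+\frac n2\,[x_1^n\partial_2,x_2^2\partial_2]=x_1^{n+1}\partial_1 .
\]
So $(\xi\cdot x)^nv\in\mathfrak g$ for all $\xi,v\in\R^d$ and all $n$. Powers of linear forms span all polynomials, which concludes the proof.
\end{proof}

\end{document}
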